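# The optimal modulus of continuity in the cohomological equation for interval exchange maps

Claude

*Autonomous unpublished manuscript*

## Module de continuité optimal dans l'équation cohomologique des échanges d'intervalles

**Abstract.** We determine how much regularity beyond one derivative is needed to solve $\Psi-\Psi\circ T=\Phi$, modulo step functions, for almost every interval exchange map $T$. For each $1\le p\le\infty$ the answer is the convergence of a series built from the $L^p$ modulus of continuity of $D\Phi$. If it converges, every datum has a continuous solution. If it diverges, there are infinitely many obstructions to a bounded solution. In particular the modulus $(\log 1/t)^{-b}$ suffices exactly when $b>1$, and Dini's condition does not suffice.

**Résumé.** Pour presque tout échange d'intervalles, nous donnons une condition nécessaire et suffisante, portant sur le module de continuité $L^p$ de $D\Phi$, pour que l'équation cohomologique soit résoluble modulo les fonctions en escalier.

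**Contents**

0. French abridged version
1. Moduli of continuity and the cohomological equation. Main Theorem
2. Teichmüller disks and recurrence
3. A harmonic energy and its decay
4. The weak type estimate
5. Proof of the theorem: the convergent case
6. Proof of the theorem: the divergent case

## 0. French abridged version

Soit $\omega$ un module de continuité concave. Notons $B^\omega_p$ l'espace des fonctions dont la dérivée est de moyenne nulle et a, sur chaque intervalle, un module de continuité $L^p$ en $O(\omega)$. La série $S_p(\omega)$ est définie en (2).

**Théorème.** *Si $S_p(\omega)<\infty$, alors, pour presque tout $T$, tout élément de $B_p^\omega$ est somme d'une fonction constante sur chaque intervalle et du cobord d'une fonction continue. Si $S_p(\omega)=\infty$, les sommes de ce type, même avec une fonction de transfert seulement bornée, forment pour presque tout $T$ un sous-espace de codimension infinie.*

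**Esquisse de preuve.** On transporte les composantes de la donnée jusqu'aux singularités d'une suspension. La fonction de Green entre deux telles composantes est la valeur au bord d'une fonction holomorphe sur le disque de Teichmüller. Elle vérifie une inégalité de type $L^1$ faible, dont la constante décroît exponentiellement avec l'écart des échelles. La réciproque utilise les tours associées aux grands quotients partiels.

## 1. Moduli of continuity and the cohomological equation. Main Theorem

**1.1** We keep the notation of [MMY1]. An interval exchange map (i.e.m.) $T$ of $I=[0,1)$ translates $d\ge2$ intervals $I_\alpha$. It is given by an admissible pair $(\pi_0,\pi_1)$ and a length vector $\lambda$ in the simplex $\Delta(\pi_0,\pi_1)$, which carries Lebesgue measure. Let $\Gamma$ be the space of functions constant on each $I_\alpha$. We study the equation
$$\Phi=\chi+\Psi-\Psi\circ T,\qquad \chi\in\Gamma. \tag{1}$$

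**1.2** A *modulus* is a nonzero, continuous, nondecreasing, concave function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. For $1\le p\le\infty$ put
$$\omega_p(\varphi,t)=\max_\alpha\sup_{0<r\le t}\|\varphi(\cdot+r)-\varphi\|_{L^p(I_\alpha\cap(I_\alpha-r))}.$$
Let $B^\omega_p$ be the Banach space of functions $\Phi$, absolutely continuous on each $I_\alpha$, with $\int_I D\Phi=0$ and
$$\|\Phi\|_\infty+\|D\Phi\|_p+\sup_{t>0}\frac{\omega_p(D\Phi,t)}{\omega(t)}<\infty .$$
The function $\psi(x)=x\log(e+1/x)$ is increasing and concave. Define
$$S_1(\omega)=\sum_{n\ge0}\psi\big(\omega(2^{-n})\big),\qquad S_p(\omega)=\sum_{k\ge0}\psi\big(2^k\omega(2^{-2^k})\big)\quad(1<p\le\infty). \tag{2}$$

**Theorem.** *Let $(\pi_0,\pi_1)$ be admissible, let $\omega$ be a modulus and let $1\le p\le\infty$.*

*(a) If $S_p(\omega)<\infty$, then for almost every $T\in\Delta(\pi_0,\pi_1)$ there is a bounded linear map $\Phi\mapsto(\chi,\Psi)$ from $B_p^\omega$ to $\Gamma\times C(\bar I)$ which solves (1).*

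*(b) If $S_p(\omega)=\infty$, then for almost every $T\in\Delta(\pi_0,\pi_1)$ the data $\Phi\in B_p^\omega$ for which (1) has a solution with $\Psi\in L^\infty$ form a meagre subspace of infinite codimension.*

**Complement.** *Let $M$ be a translation surface whose $\mathrm{SL}(2,\mathbb R)$-orbit closure has no zero Kontsevich–Zorich exponent, and let $S_p(\omega)<\infty$. In almost every direction, the conclusion of (a) holds for the first return map to any horizontal segment of $M$.*

**1.3 Remarks.** (1) Write $L_1=\log(1/t)$, $L_2=\log L_1$, $L_3=\log L_2$. The modulus $L_1^{-b}$ is sufficient if and only if $b>1$. The modulus $L_1^{-1}L_2^{-b}$ is sufficient if and only if $b>2$ when $p=1$, and $b>1$ when $p>1$. The modulus $(L_1L_2L_3^2)^{-1}$ satisfies Dini's condition and is sufficient for no $p$.

(2) The theorem of [MMY1], developed in [MMY2], is the case $p=1$, $\omega(t)=t$, that is $D\Phi\in \mathrm{BV}$. The best earlier results known to us require $1+\varepsilon$ derivatives. They are due to Marmi and Yoccoz [MY] in the Hölder scale and to Forni [Fo3] in the Sobolev scale, and they also give more regular solutions. See [CE] for directions on a fixed surface, [FMM] for wider Diophantine classes and [FK] for singular data. For almost every rotation, conditions on Fourier coefficients are studied in [Ro]. We have not found criterion (2) in the literature, even for $d=2$.

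(3) The use of boundary values of functions holomorphic in the direction comes from Forni [Fo1]. Combining weak $L^1$ bounds with the decay of fractional moments is inspired by localization theory [AM]. Lemma 1 is Margulis' drift argument, and Lemma 2 is due to Stein and Weiss [SW]. Counterexamples built as sums of coboundaries are classical for rotations; see [Vo].

(4) Unlike [MMY1], we do not describe the full measure set by an explicit Diophantine condition. We make no claim for surfaces with zero exponents, and (b) is proved only for almost every i.e.m.

## 2. Teichmüller disks and recurrence

**2.1** A translation surface $M$ has area $1$ and carries a finite nonempty set $\Sigma$ containing its cone points. Let $X,Y$ be the vector fields dual to $dx,dy$, and let $\ell(M)\le2$ be the length of a shortest saddle connection.

For $z=s+i\eta$ in the upper half-plane $\mathbb H$, let $M_z$ be the same surface with the holomorphic form $\eta^{-1/2}(dx+z\,dy)$. Then $t\mapsto M_{s+ie^{-2t}}$ is the Teichmüller geodesic of the direction $Y_s=Y-sX$. Moving $z$ by a bounded hyperbolic distance changes lengths by a bounded factor.

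Fix $M$ and choose $s$ uniformly in $Q_0=[-\frac12,\frac12)$. Cut $Q_0$ into $4^j$ equal intervals. Let $\mathcal F_j$ be the $\sigma$-algebra they generate, and $s_j$ the centre of the one containing $s$. Put
$$z_j=s_j+i4^{-j},\qquad M_j=M_{z_j},\qquad \ell_j=\ell(M_j).$$
The flat coordinates of $M_j$ are $x_j=2^j(x+s_jy)$ and $y_j=2^{-j}y$. The leaves of $Y_s$ are the lines $x_j+\sigma y_j=\mathrm{const}$, where $\sigma=4^j(s-s_j)$ is uniform in $Q_0$ and independent of $\mathcal F_j$. So $(M_j)$ is a Markov chain.

The point $z_j$ stays at bounded distance from the ray from $i$ to $s$. Hence, for a positive function varying by bounded factors on unit balls, the expectation at $z_j$ is at most a constant times the average on the circle of centre $i$ through $i4^{-j}$.

Constants $C,c>0$ may depend on $M$ and change from line to line.

**2.2** We use four known results.

**(K1)** [EM, Theorems 5.1, 5.2] For $r\le3$, there are at most $C(r/\ell)^{1.1}$ saddle connections of length at most $r$. The averages of $\ell^{-5/4}$ on circles centred at a given surface are bounded. (Marked points reduce to cone points by a cover ramified over $\Sigma$.) Consequently
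$$\sup_j\mathbb E\,\ell_j^{-5/4}<\infty,\qquad \sup_j\|W_j\|_{L^{1.1}}<\infty,\qquad\text{where } W_j=1+\sum_{|v|\le3}|v|^{-1}. \tag{3}$$
The sum runs over the saddle connections of $M_j$, so that $W_j\le C\ell_j^{-1.1}$.

**(K2)** [Fo2, Lemma 6.9] Functions $w$ of mean zero satisfy $\|w\|_2\le C\ell^{-1}\|dw\|_2$. (This is elementary in genus one.)

In the next two statements marked points are forgotten.

**(K3)** [Fo2] Let $H^\perp\subset H^1(M,\mathbb R)$ be the symplectic orthogonal of $[dx],[dy]$. On $H^\perp$, the logarithmic derivative of the Hodge norm along the Teichmüller flow is bounded in absolute value by a continuous function $\Lambda<1$ on the stratum. The Masur–Veech measures have no zero exponent.

**(K4)** [EMM, Theorems 2.1, 2.2, Proposition 2.13] Every orbit closure supports an ergodic affine measure, which defines its exponents. Let $\mathcal E$ be a closed $\mathrm{SL}(2,\mathbb R)$-invariant subset of a stratum, possibly empty. There are $b>0$ and a rotation invariant function $V\ge1$, finite off $\mathcal E$, such that:

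- the sublevel sets of $V$ are relatively compact in the complement of $\mathcal E$;
- $V$ changes by a bounded factor under bounded elements of $\mathrm{SL}(2,\mathbb R)$;
- for each $\varepsilon>0$, the averages of $V$ on all large enough circles are at most $\varepsilon V+b$.

**2.3** After enlarging $b$, the inequality
$$\mathbb E\big(V(N_{n+1})\mid N_n\big)\le V(N_n)/4+b \tag{4}$$
holds for two Markov chains $(N_n)$. The first is the random walk whose steps are uniform on a circle of large fixed radius $R$. The second is $(M_{j+nr_0})_n$, for a large fixed $r_0$. In particular $\sup_j\mathbb E V(M_j)<\infty$ if $M\notin\mathcal E$.

**Lemma 1.** *Assume (4). If $0\le\phi\le1$ and $\sup_{V\le4b}\phi<1$, then $\mathbb E\big(\prod_{n<r}\phi(N_n)\mid N_0\big)\le CV(N_0)e^{-cr}$.*

*Proof.* Let $\tilde V=1+\varepsilon V$. The product $\phi(N_n)\,\mathbb E(\tilde V(N_{n+1})\mid N_n)$ is at most $1+\varepsilon V/2$ where $V>4b$, and at most $(1+2\varepsilon b)\sup_{V\le 4b}\phi$ elsewhere. For small $\varepsilon$, both are at most $e^{-c}\tilde V(N_n)$. Iterate. ∎

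**2.4** Write $\|\xi\|_w=\sup_{t>0} t\,\mathbb P(|\xi|>t)$.

**Lemma 2.** *If $\|\xi_i\|_w\le c_i$ and $\sum\psi(c_i)\le A$, then $\big\|\sum|\xi_i|\big\|_w\le C(A)$.*

*Proof.* Outside an event of probability $A/t$, all $|\xi_i|$ are at most $t$. The terms with $|\xi_i|\le c_it/2A$ add up to at most $t/2$. The sum of those with $c_it/2A<|\xi_i|\le t$ has expectation at most $\sum c_i(1+\log(2A/c_i))\le C(A)$. Apply Markov's inequality. ∎

## 3. A harmonic energy and its decay

**3.1** Let $\|\cdot\|_z$ be the $L^2$ norm of 1-forms on $M_z$:
$$\|a(dx+s\,dy)+a'dy\|_z^2=\eta\|a\|_2^2+\eta^{-1}\|a'\|_2^2 .$$
Let $\mathcal Z$ be the space of real closed $L^2$ forms. Fix a Lagrangian subspace $L\subset H^1(M,\mathbb R)$, and let $\mathcal Z_L$ consist of the closed forms whose class lies in $L$. For a real $L^2$ form $\beta$, define
$$h_\beta(z)=\inf_{\zeta\in\mathcal Z_L}\|\beta-\zeta\|_z^2 .$$
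When $\beta=f\,dy$, we write $f$ instead of $\beta$ in subscripts.

**Lemma 3.** *There is a unique $a_\beta(z)\in L^2(M,\mathbb C)$ such that $\beta_z=a_\beta(z)(dx+z\,dy)$ differs from $\beta$ by an element of $\mathcal Z_L\otimes\mathbb C$. It is holomorphic in $z$. The functions $F_{\beta,\gamma}(z)=\int\gamma\wedge\beta_z$ satisfy*
$$\operatorname{Im}F_{\beta,\beta}=h_\beta,\qquad |F_{\beta,\gamma}|\le\|\gamma\|_z\sqrt{2h_\beta},\qquad F_{f,g}=F_{g,f}.$$

*Proof.* The space $\mathcal Z_L$ is isotropic for $\int\cdot\wedge\cdot$. By the Hodge decomposition, its orthogonal complement is $*\mathcal Z_L$. Let $\beta^\perp$ be the projection of $\beta$ on $*\mathcal Z_L$. Then $\beta_z=\beta^\perp+i*\beta^\perp$ has type $(1,0)$ and the required property. This gives the first two formulas.

A form $\zeta\in\mathcal Z_L\otimes\mathbb C$ of type $(1,0)$ has $\|\zeta\|_z^2=i\int\zeta\wedge\bar\zeta=0$, which gives uniqueness. So $(\zeta,a)\mapsto\zeta+a(dx+z\,dy)$ is an isomorphism depending affinely on $z$, and its inverse is holomorphic.

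For symmetry, take $\beta=f\,dy$ and $\gamma=g\,dy$. Expand $\int(\gamma-\gamma_z)\wedge(\beta-\beta_z)=0$, using $\gamma\wedge\beta=\gamma_z\wedge\beta_z=0$. ∎

Thus $h_\beta$ is a nonnegative harmonic function. By the Poisson formula and Harnack's inequality, for $k\ge j$ and $\mathcal F_j$-measurable $\beta$,
$$\mathbb E\big(h_\beta(z_k)\mid\mathcal F_j\big)\le Ch_\beta(z_j). \tag{5}$$

**3.2 Boundary values.** Let $F$ be holomorphic on $\mathbb H$ with $\operatorname{Im}F\ge0$. Kolmogorov's theorem, in its maximal form [Ga, Chapter III], says that $F$ has boundary values almost everywhere and that
$$\Big\|\sup_{0<\eta\le1}|F(s+i\eta)-F(i)|\Big\|_w\le C\operatorname{Im}F(i).$$
Rescale this to $z_k$ and apply it to $4F_{f,g}=F_{f+g,f+g}-F_{f-g,f-g}$. Then replace $(f,g)$ by $(rf,g/r)$ and optimize in $r$. Together with Lemma 3, this gives, for $\mathcal F_k$-measurable $f,g$,
$$\mathbb P\Big(\sup_{0<\eta\le4^{-k}}|F_{f,g}(s+i\eta)|>t\ \Big|\ \mathcal F_k\Big)\le\frac Ct\,\|g\,dy\|_{z_k}\,h_f(z_k)^{1/2}. \tag{6}$$

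We shall use the following expansion, obtained from Fourier series and a cutoff. Given a plane rectangle, there are smooth real functions $e_i$ ($i\ge1$), supported in a slightly larger one, with $\|e_i\|_{C^2}\le1$, such that every smooth $f$ supported in the rectangle is
$$f=\sum c_ie_i,\qquad |c_i|\le Ci^{-2}\|f\|_{C^6}. \tag{7}$$

Cover $M\setminus\Sigma$ by countably many rectangles, and use (6), (7), Lemma 2 and dominated convergence. For almost every $s$, the limit $F_{f,g}(s)$ of $F_{f,g}(s+i\eta)$ then exists for all $f,g\in C_c^\infty(M\setminus\Sigma)$. In other words $a_f(s+i\eta)$ converges to a distribution $a_f$, with $\langle a_f,g\rangle=-F_{f,g}(s)$. Since $f\,dy-a_f(z)(dx+z\,dy)$ is closed, $(Y-zX)a_f(z)=-Xf$. Hence
$$Y_sa_f=-Xf . \tag{8}$$

**3.3 Closed forms.** For closed $\zeta$, the number $h_\zeta(z)^{1/2}$ is the Hodge distance from $[\zeta]$ to $L$. From now on, $\mathcal E$ is the set of surfaces for which $h_\zeta$ is a nonzero constant for some $L$ and some closed $\zeta$. It is invariant. It is closed, because normalized pairs $(L,[\zeta]\bmod L)$ form a compact family.

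Consider an Oseledets regular surface. The distance from $[\zeta]\notin L$ to $L$ is the ratio of the volumes of $L+\mathbb R[\zeta]$ and $L$, so it grows at a rate equal to one of the exponents. A regular surface without zero exponent is therefore not in $\mathcal E$. As $\mathcal E$ is closed and invariant, the surface of the Complement is not in $\mathcal E$ either.

*We assume $M\notin\mathcal E$ until the end of Section 5.*

**Lemma 4.** *For $k\ge j$ and $\zeta$ closed and $\mathcal F_j$-measurable,*
$$\mathbb E\big(h_\zeta(z_k)^{1/2}\mid\mathcal F_j\big)\le CV(M_j)^{1/3}e^{-c(k-j)}h_\zeta(z_j)^{1/2}.$$

*Proof.* Replacing $M$ by $M_j$, we may take $j=0$, provided the constants are uniform in $M$. Write $h=h_\zeta$ and assume $h(i)=1$.

Let $\phi(M)$ be the maximum, over all $L$ and $\zeta$ with $h_\zeta(i)=1$, of the average of $h_\zeta^{1/2}$ on the circle of centre $i$ and radius $R$. This function is continuous. By Jensen's inequality, $0<\phi\le1$, and $\phi<1$ off $\mathcal E$.

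Let $(Z_n)$ be the random walk of 2.3 in $\mathbb H$, started at $i$, and put $\Pi_r=\prod_{n<r}\phi(M_{Z_n})$. Then $h(Z_r)^{1/2}/\Pi_r$ is a supermartingale. By Cauchy–Schwarz, $\mathbb E\,h(Z_r)^{1/4}\le(\mathbb E\,\Pi_r)^{1/2}$. Since $\mathbb E\,h(Z_r)=1$, Hölder's inequality and Lemma 1 give
$$\mathbb E\,h(Z_r)^{1/2}\le(\mathbb E\,\Pi_r)^{1/3}\le CV(M)^{1/3}e^{-cr}.$$

Take $k\ge1$ and $r=\lfloor k/R\rfloor$. Up to time $r$, the walk stays in the half-plane $\operatorname{Im}z>4^{-k}$. Let $P(z,s)$ be the Poisson kernel of that half-plane. Jensen's inequality gives
$$\int P(z,s)\,h(s+i4^{-k})^{1/2}ds\le h(z)^{1/2}.$$
Put $z=Z_r$ and take expectations. We have $\mathbb E P(Z_r,s)=P(i,s)\ge c$ on $Q_0$, and the lemma follows. ∎

**3.4 Smooth forms.** In the next lemma, $N$ is any surface and $N_r$ is its image at time $r$ under the Teichmüller flow. We write $\|\cdot\|_r$ for the corresponding norm and $P_r=C/\ell(N_r)\ge1$ for the constant in (K2).

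**Lemma 5.** *Let $f\in C_c^\infty(N\setminus\Sigma)$ and $\rho=\exp\big(-\int_{t/4}^{t/2}(1-\Lambda(N_r))\,dr\big)$. The distance from $f\,dy$ to $\mathcal Z$ for $\|\cdot\|_t$ is at most*
$$CP_{t/4}P_{t/2}P_t\,(e^{-t/4}+\rho)\,(\|Xf\|_2+\|X^2f\|_2).$$

*Proof.* This distance is the supremum of $|\int wXf|$ over functions $w$ of mean zero with $\|dw\|_t\le1$. Such a function has $\|w\|_2\le P_t$ and $\|Yw\|_2\le e^{-t}$.

Write $w\,dx=\zeta+\xi$, with $\zeta$ closed and $\xi$ orthogonal to $\mathcal Z$ at time $t/2$. Since $d(w\,dx)=-Yw\,dx\wedge dy$, the same duality gives $\|\xi\|_{t/2}\le P_{t/2}e^{-t}$. Also $\|\zeta\|_{t/2}\le e^{-t/2}P_t$. The class of $\zeta$ lies in $H^\perp$, because $\int w=0$ and $\xi$ is orthogonal to $dx$ and $dy$.

At time $t/4$, write $\zeta=\zeta_0+dw_0$, with $\zeta_0$ harmonic and $w_0$ of mean zero. By (K3) and (K2),
$$\|\zeta_0\|_{t/4}\le\rho e^{-t/4}P_t,\qquad \|w_0\|_2\le P_{t/4}e^{-t/4}P_t .$$
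Finally
$$\int wXf=\int(\xi+\zeta_0)\wedge(Xf)\,dy-\int w_0X^2f,$$
and $\|(Xf)dy\|_r=e^r\|Xf\|_2$. ∎

**Lemma 6.** *Let $f\in C_c^\infty(M\setminus\Sigma)$ be $\mathcal F_j$-measurable. Write $f\,dy=\hat f\,dy_j$, and assume that $\|\hat f\|_2\le C$ and $\|\partial_{x_j}\hat f\|_2+\|\partial^2_{x_j}\hat f\|_2\le C\ell_j^{-2}$. Then, for $k\ge j$,*
$$\mathbb E\,h_f(z_k)\le C,\qquad \mathbb E\,h_f(z_k)^{1/2}\le Ce^{-c(k-j)}.$$

*Proof.* The first bound is (5). Put $n=k-j$ and $l=j+\lfloor n/2\rfloor$. Let $\delta$ be the distance from $f\,dy$ to $\mathcal Z$ at $z_l$. We bound $\delta$ by Lemma 5, with $N=M_{s+i4^{-j}}$ and $t=(l-j)\log2$.

Each visit of the second chain of 2.3 to $\{V\le4b\}$, between the times $t/4$ and $t/2$, contributes a fixed factor less than $1$ to $\rho$. Lemma 1 therefore gives $\mathbb E\rho\le Ce^{-cn}$. By (3), the four systoles involved exceed $e^{-\varepsilon n}$ outside an event of probability $Ce^{-\varepsilon n}$. For small $\varepsilon$, it follows that $\delta\le Ce^{-cn}$ outside an event of probability $Ce^{-cn}$. Since $\delta^2\le h_f(z_l)$ has bounded expectation, $\mathbb E\delta\le Ce^{-cn}$.

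Write $f\,dy=\zeta+\beta$, with $\zeta$ closed and $\|\beta\|_{z_l}=\delta$. Then $h_\zeta(z_l)\le4h_f(z_l)$. Apply (5) to $\beta$ and Lemma 4 to $\zeta$:
$$\mathbb E\,h_f(z_k)^{1/2}\le C\,\mathbb E\delta+Ce^{-cn}\,\mathbb E\big(V(M_l)^{1/3}h_f(z_l)^{1/2}\big).$$
The last expectation is bounded, by Cauchy–Schwarz. ∎

## 4. The weak type estimate

**4.1** Let $I$ be a horizontal segment whose interior avoids $\Sigma$, and let $T$ be the first return map of $Y_s$ to $I$. For almost every $s$, no saddle connection has direction $Y_s$, so the flow and $T$ are minimal [Ke].

A *bump of order $n$* is a smooth function $\kappa$ with compact support of diameter less than $2^{-n}$ in the interior of $I$, such that $|D^r\kappa|\le2^{nr}$ for $0\le r\le6$.

**Proposition.** *There are random variables $K_n$ with $\sup_n\|K_n\|_w<\infty$ and the following property. For almost every $s$, every $I$, and every $n$ large enough in terms of $I$, each bump of order $n$ admits a solution of (1) with $\Psi\in C(\bar I)$ and $\|\Psi\|_\infty\le C(I)K_n$.*

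In this section "vertical" refers to $Y_s$, and $x$ stands for $x+sy$. A *rectangle* is a map from a plane rectangle to $M\setminus\Sigma$ which is locally a translation in the coordinates $(x,y)$. It may overlap itself.

**4.2 Multiplicity.** Let $\mu_n$ be $2$ plus the supremum of $1/|v_x|$ over the saddle connections $(v_x,v_y)$ of $M_{s+i4^{-n}}$ with $|v_y|\le2$.

**Lemma 7.** *A rectangle of width $2^{-n}$, of any height, covers each point at most $\mu_n$ times. Moreover $\mathbb P(\mu_n>t\mid\mathcal F_n)\le CW_n/t$.*

*Proof.* Work on $M_{s+i4^{-n}}$, where the width is $1$. If a point has $\mu\ge3$ preimages, two of them differ by a vector $v$ with $|v_x|\le1/(\mu-1)\le1/2$. The map is then invariant under translation by $v$ wherever this makes sense. So a horizontal segment of length $1/2$ lies in a cylinder whose core has holonomy $v'=v/r$, for some integer $r\ge1$. The area of the cylinder is at least $|v'_y|/2$, so $|v'_y|\le2$. Its boundary contains a saddle connection parallel to $v'$ and no longer than $v'$. Hence $\mu\le\mu_n$.

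If $\mu_n>t\ge4$, some saddle connection $(v_1,v_2)$ of $M_n$, of length at most $3$, has $|v_1+\sigma v_2|<2/t$. For each one, this has probability at most $C/(t|v|)$. ∎

**4.3 Transport to the singularities.** The disc of radius $\ell_j/2$ around a point of $\Sigma$ in $M_j$ contains one lower half-disc for each $2\pi$ of angle. A *cone function of level $j$* is a function $f$, supported in such a half-disc, with
$$f\,dy=\ell_j^{-1}\tilde f(x_j/\ell_j,\,y_j/\ell_j)\,dy_j .$$
Here the origin is the singular point, $\tilde f$ is smooth and supported in $[-\frac15,\frac15]\times[-\frac3{10},-\frac15]$, and $\|\tilde f\|_{C^6}\le C$. Such a function satisfies
$$\|Xf\|_1\le C,\qquad\|Xf\|_\infty\le C\ell_j^{-2},\qquad\|f\|_1\le C2^{-j}\ell_j. \tag{9}$$

By (7), there is a countable $\mathcal F_j$-measurable family $\mathcal B_j$ of functions $e$, with weights $p_e$, such that every cone function of level $j$ is $\sum c_ee$ with $|c_e|\le Cp_e$. In each half-disc the weights are the numbers $i^{-2}$. Each $e\in\mathcal B_j$ satisfies the hypotheses of Lemma 6. For $m\geq j$ put
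$$H_{j,m}=\sum_{e\in\mathcal B_j}p_e\,h_e(z_m)^{1/2}.$$
Then $h_f(z_m)^{1/2}\le CH_{j,m}$ for every cone function $f$ of level $j$, and $\mathbb EH_{j,m}\le Ce^{-c(m-j)}$.

Define the $\mathcal F_j$-measurable events
$$A_{n,j}=\{c_0\le2^{j-n}/\ell_j\le1/100\}.$$
The ratios $\ell_{j+1}/\ell_j$ are bounded above and below. So we can choose $c_0$ and $n_0$ such that, for each $n\ge n_0$, at least one $A_{n,j}$ with $j\ge0$ occurs. This event forces $j<n$, and $\mathbb P(A_{n,j})\le C2^{j-n}$ by (3).

Let $\kappa$ be a bump of order $n$, and suppose that $A_{n,j}$ occurs. Take a compact segment $J$ of length $2^{-n}$ in the interior of $I$ which contains the support of $\kappa$. Flow $J$ upwards until it first meets $\Sigma$. The last part of the strip swept out lies in a lower half-disc of $M_j$. If the strip is too short to cross the range $-\frac3{10}\le y_j/\ell_j\le-\frac15$, extend it downwards inside that half-disc.

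On $M_j$ this strip has width between $c_0\ell_j$ and $\ell_j/100$, and $|\sigma|\le1/2$. We therefore obtain a rectangle $J\times[y_-,y_+]$ containing $J\times\{0\}$, and a smooth probability density $\theta$ on $[y_-,y_+]$, such that $\kappa(x)\theta(y)$ is a cone function of level $j$. We call it the *transport* of $\kappa$.

**4.4 Solving for a bump.** Let $f=\kappa\theta$ be the transport of $\kappa$. Let $\Phi_f(x)$ be the integral of $f$ along the orbit from $x$ to $Tx$.

Push the function $\kappa(x)\big(1_{y\ge0}-\int_{-\infty}^y\theta\big)$ forward to $M$, summing over preimages. Let $u$ be the trace on $I$, from below, of the result. Then $u$ is continuous on $\bar I$, and Lemma 7 gives $\|u\|_\infty\le\mu_n$. Integration along orbits gives
$$\kappa=\Phi_f+u\circ T-u. \tag{10}$$

By (8), $a_f$ has a trace $a$ on the interior of $I$, which is a distribution. It satisfies $a-a\circ T=D\Phi_f$ inside each $I_\alpha$. If $a=D\Psi_f$ with $\Psi_f$ continuous on $\bar I$, then $\operatorname{Re}\Psi_f-u$ solves (1) for the datum $\kappa$. We claim that
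$$\operatorname{osc}\Psi_f\le C(I)\sum_{m\ge m_0} r_m,\qquad r_m=\sup\{|\langle a,\kappa'\rangle|:\kappa'\text{ a bump of order }m\}, \tag{11}$$
and that $\Psi_f$ is continuous whenever the series converges. Here $m_0\ge n_0$ is fixed with $2^{-m_0}<|I|/3$.

Indeed, let $\Psi_m$ be the average of a primitive of $a$ against a smooth probability kernel of scale $2^{-m}$, supported to the right of the point. On the left two thirds of $I$, we have $|\Psi_{m+1}-\Psi_m|\le Cr_m$ and $|D\Psi_{m_0}|\le C2^{m_0}r_{m_0}$. Use the reflected kernel on the right two thirds. This proves the claim.

Now let $g$ be the transport of a bump $\kappa'$ of order $m$, at a level $k$ for which $A_{m,k}$ occurs. Integrating (8) along its rectangle gives
$$|\langle a,\kappa'\rangle|\le|F_{f,g}(s)|+E,\qquad E=\sup_{\mathcal R}\Big|\iint_{\mathcal R}\kappa'(x)\,Xf\,dx\,dy\Big|. \tag{12}$$
The supremum is over rectangles of width $2^{-m}$ whose horizontal side carries $\kappa'$.

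By (9) and Lemma 7, $E\le C\mu_m$. An integration by parts in $x$ also gives $E\le C2^{m-n}\mu_m$.

For $m\ge n$ we need a third bound. Let $0<\varepsilon\le1$. Multiply $\kappa'$ by a function of $y$ which vanishes at both ends of $\mathcal R$, has slope at most $(\varepsilon2^m)^{-1}$, and equals $1$ at distance $\varepsilon2^m$ or more from the ends. This changes the integral by at most $2\varepsilon\|Xf\|_\infty$. The push-forward $w$ of the product is Lipschitz, with $\|dw\|_{z_m}\le C\mu_m/\varepsilon$. Since $dw$ belongs to the isotropic space $\mathcal Z_L$,
$$\Big|\int wXf\Big|=\Big|\int dw\wedge f\,dy\Big|\le\|dw\|_{z_m}\,h_f(z_m)^{1/2}.$$
Choose $\varepsilon=H_{j,m}^{1/2}$ when this is at most $1$. As $\ell_j^{-2}\le C4^{n-j}$, we get
$$E\le C\mu_m\min\big(1,\,4^{n-j}H_{j,m}^{1/2}\big)\qquad(m\ge n). \tag{13}$$

**4.5 Proof of the Proposition.** For $e\in\mathcal B_j$ and $e'\in\mathcal B_k$, let $F^*_{e,e'}$ be the supremum of $|F_{e,e'}(s+i\eta)|$ over $0<\eta\le4^{-\max(j,k)}$. Put
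$$\xi_{n,j,m}=1_{A_{n,j}}\min\big(1,4^{n-j}H_{j,m}^{1/2}\big).$$
By (10)–(13), the required bound on $\Psi$ holds with
$$K_n=\sum_{n_0\le m\le n}2^{m-n}\mu_m+\sum_{j<n\le m}\mu_m\,\xi_{n,j,m}+\sum_{m,j,k,e,e'}1_{A_{n,j}\cap A_{m,k}}\,p_ep_{e'}F^*_{e,e'}.$$
We estimate the weak norm of each term.

In the first sum, Lemma 7 and (3) give the bound $C2^{m-n}$.

In the second sum, $\xi=\xi_{n,j,m}$ is $\mathcal F_m$-measurable and
$$\mathbb E\xi\le C\min\big(2^{j-n},\,4^{n-j}e^{-c(m-j)}\big)\le Ce^{-c'(m-j)}.$$
The last step takes a geometric mean with weights $2/3$ and $1/3$. By Lemma 7, (3) and Hölder's inequality,
$$\|\mu_m\xi\|_w\le C\,\mathbb E(W_m\xi)\le C(\mathbb E\xi)^{1/11}\le Ce^{-c''(m-j)}.$$

In the third sum, suppose that $j\le k$; the other case is the same, since $F_{e,e'}=F_{e',e}$. The event $A=A_{n,j}\cap A_{m,k}$ is $\mathcal F_k$-measurable. By (6), Lemma 6 and Cauchy–Schwarz,
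$$\|1_AF^*_{e,e'}\|_w\le C\,\mathbb E\big(1_Ah_e(z_k)^{1/2}\big)\le C\min\big(\mathbb P(A)^{1/2},e^{-c|k-j|}\big)\le Ce^{-c'((n-j)+(m-k)+|k-j|)}.$$

In all three cases, the sum of the values of $\psi$ at these bounds, weights included, is bounded independently of $n$. Lemma 2 concludes the proof. ∎

## 5. Proof of the theorem: the convergent case

**5.1** We first prove the Complement, for $s\in Q_0$. The other directions are obtained by shearing $M$.

For $\Psi_0\in C^\infty(\bar I)$, consider the vector $\big(\int_{I_\alpha}D(\Psi_0-\Psi_0\circ T)\big)_\alpha$. A vector orthogonal to all of these defines a $T$-invariant step function, which is constant by minimality. So these vectors fill the hyperplane of vectors with zero sum.

Since $\int D\Phi=0$, we may subtract from $\Phi$ a smooth coboundary and an element of $\Gamma$, both depending linearly and boundedly on $\Phi$, so that $\Phi$ vanishes at both ends of each $I_\alpha$.

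**5.2** Halve each $I_\alpha$ repeatedly. For large $n$, let $\mathcal D_n$ be the resulting partition of $I$ into intervals with lengths in $[2^{-n-1},2^{-n})$. Let $\mathsf E_n$ be the corresponding conditional expectation, and put $\varphi=D\Phi$ and $\Delta_n=\mathsf E_{n+1}-\mathsf E_n$.

The Faber–Schauder expansion reads $\Phi=\sum_Jc_J\tau_J$, where $\tau_J$ is the tent function of height $1$ on the dyadic interval $J$. We have
$$2\sum_{J\in\mathcal D_n}|c_J|=\|\Delta_n\varphi\|_1,\qquad \|\varphi-\mathsf E_n\varphi\|_p\le C\omega_p(\varphi,2^{-n}).$$

Let $J\in\mathcal D_n$. Subtract from $\tau_J$ a smooth function on $J$ equal to $1$ at the midpoint. Then use a partition of unity adapted to the distance to the three corners. This writes $\tau_J=\sum_{i\ge0}2^{-i}\kappa_i$, where each $\kappa_i$ is a bounded combination of bumps of order $n+i$.

So (1) has a continuous solution for the datum $\tau_J$, of norm at most $C(I)K'_n$, where $K_n'=\sum_i2^{-i}K_{n+i}$. By Lemma 2, $\sup\|K_n'\|_w<\infty$. The finitely many tents of earlier generations are solved in the same way.

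Fix one solution for each tent and add them with the coefficients $c_J$. This gives the required bounded linear map as soon as, for some finite $C(s)$,
$$\sum_nK'_n\|\Delta_n\varphi\|_1\le C(s)\,C(I)\,\|\Phi\|_{B^\omega_p}. \tag{14}$$

**5.3** Let $p=1$. Then $\|\Delta_n\varphi\|_1\le C\omega(2^{-n})\|\Phi\|$. By Lemma 2, $\sum K_n'\omega(2^{-n})$ is almost surely finite when $S_1(\omega)<\infty$. This gives (14).

Let $p>1$. We may assume $p\le2$. Paley's inequality for the Haar square function and Minkowski's inequality give
$$\Big(\sum_{n\ge 2^k}\|\Delta_n\varphi\|_p^2\Big)^{1/2}\le C\|\varphi-\mathsf E_{2^k}\varphi\|_p\le C\omega(2^{-2^k})\|\Phi\| .$$
Put $U_k=2^{-k}\big(\sum_{2^k\le n<2^{k+1}}K_n'^2\big)^{1/2}$. Truncating at the level $t2^k$,
$$\mathbb P(U_k>t)\le\sum_n\mathbb P(K_n'>t2^k)+\frac1{(t2^k)^{2}}\sum_n\mathbb E\big(K_n'^2;\,K_n'\le t2^k\big)\le\frac Ct .$$
By Lemma 2, $\sum_k2^k\omega(2^{-2^k})U_k$ is almost surely finite when $S_p(\omega)<\infty$. Cauchy–Schwarz on each block gives (14). The Complement is proved.

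**5.4** By (K3) and 3.3, almost every surface for the Masur–Veech measure lies outside $\mathcal E$. With $L$ chosen measurably, all the series above are jointly measurable in $(M,s)$. The shear $M\mapsto M_{s+i}$ preserves the measure. By Fubini's theorem, the conclusion holds for the vertical flow of almost every surface.

The suspension data of Veech [Ve] are local coordinates on the stratum, and they include the lengths $\lambda_\alpha$. The statement is invariant under rescaling of $I$. A second application of Fubini's theorem proves (a). ∎

## 6. Proof of the theorem: the divergent case

**6.1** A *tower of width $w$ and twist $a\ge100$* is a family of disjoint intervals $T^iB$, $0\le i<q$, of length $w$, called floors, such that:

- $T$ is continuous on each floor, and $T^q$ translates $B$ by $-w/a$;
- $qw\ge c_1$, and every subinterval of $I$ of length $C_1w$ contains a floor.

The constants $c_1,C_1$ depend only on the Rauzy class.

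**Lemma 8.** *There are a filtration $(\mathcal G_j)$ of $\Delta(\pi_0,\pi_1)$ and $\mathcal G_{j+1}$-measurable functions $Y_j\ge0$ with $\mathbb P(Y_j>t\mid\mathcal G_j)\ge c/t$ for $t\ge1$. Almost surely there are numbers $\sigma_j$, with $\sigma_{j+1}\le\sigma_j/2$ and $\sigma_j\ge2^{-Cj}$ for large $j$, such that whenever $Y_j>0$ there is a tower of twist at least $Y_j$ and width in $[c\sigma_j,\sigma_j]$.*

*Proof.* The Rauzy class contains a pair with $\pi_0(\alpha)=1$ and $\pi_1(\alpha)=d$ for some letter $\alpha$ [Ra]. The Rauzy move which preserves $\pi_1$ permutes cyclically the other letters of $\pi_0$. So the class contains a pair $\pi^*$ with $\pi_1^*(\alpha)=d$, $\pi_1^*(\beta)=d-1$ and $\pi_0^*(\beta)=d$. An i.e.m. with this pair translates $I_\beta$ by $-\lambda_\alpha$.

Fix a loop at $\pi^*$ in the Rauzy diagram whose matrix is positive. Let $n_j$ be the ends of its successive non-overlapping occurrences in the Rauzy–Veech path of $T$. Let $\mathcal G_j$ be generated by the path up to time $n_j$. Let $\lambda^{(j)}$ be the length vector at that time, and $\sigma_j$ its sum. The ergodic theorem for Zorich's map and the integrability of its cocycle [Zo] give $\sigma_j\ge2^{-Cj}$ for large $j$.

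Positivity of the matrix has the following consequences.

- We have $\sigma_{j+1}\le\sigma_j/2$, and the return times $q_\gamma$ at time $n_j$ are comparable to each other.
- Given $\mathcal G_j$, the vector $\lambda^{(j)}/\sigma_j$ has a density proportional to $(\sum q_\gamma\lambda_\gamma)^{-d}$, which is bounded above and below.
- Given $\mathcal G_{j+1}$, the ratios of the coordinates of $\lambda^{(j)}$ are determined up to a bounded factor.
- The floors of the towers present just before the loop have length at most $C\sigma_j$, and each contains a floor of the tower over $I^{(j)}_\beta$.

On an atom of $\mathcal G_{j+1}$, let $Y_j$ be the infimum of $\lambda^{(j)}_\beta/\lambda^{(j)}_\alpha$, provided that this infimum is at least $100$ and the atom meets $\{\lambda_\beta^{(j)}\ge\sigma_j/2\}$. Otherwise let $Y_j=0$. The part of the simplex where $\lambda_\beta\ge1/2$ and $\lambda_\beta/\lambda_\alpha>Ct$ has measure at least $c/t$. This gives the probability bound, and the tower over $I_\beta^{(j)}$ has the required properties. ∎

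**6.2** If $\mathbb P(\xi>t)\ge c/t$ for $t\ge1$, then $\mathbb E\min(1,x\xi)\ge c'\min(1,\psi(x))$. By Lévy's conditional Borel–Cantelli lemma, $S_1(\omega)=\infty$ therefore implies, for every fixed $C$,
$$\sum_j\omega(2^{-Cj})\,Y_j=\infty\quad\text{almost surely.} \tag{15}$$

Next let $Y_k^*=\max_{2^k\le j<2^{k+1}}Y_j$. For $t\ge1$,
$$\mathbb P(Y^*_k>2^kt\mid\mathcal G_{2^k})\ge1-(1-c2^{-k}/t)^{2^k}\ge c'/t.$$
Put $t_k=2^{-2^{k+k_0}}$ and $\varepsilon_k=\omega(t_k)$, with $k_0$ large and fixed. Let $b_k=2^k(\varepsilon_k-\varepsilon_{k+1})$. Then $2^k\varepsilon_k=\sum_{i\ge0}2^{-i}b_{k+i}$, whence $\psi(2^k\varepsilon_k)\le C\sum_i2^{-i/2}\psi(b_{k+i})$. So, for $p>1$, the condition $S_p(\omega)=\infty$ implies $\sum\psi(b_k)=\infty$. Lévy's lemma then gives
$$\sum_k(\varepsilon_k-\varepsilon_{k+1})\,Y_k^*=\infty\quad\text{almost surely.} \tag{16}$$

We also need an elementary bound. Let $(t_k)$ be any decreasing sequence and $\varepsilon_k=\omega(t_k)$. If $t_k\le w_k^2$ and $\sum w_k\le C$, then
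$$\sum_{k\le N}(\varepsilon_k-\varepsilon_{k+1})\min(1,t/w_k)\le C\omega(t). \tag{17}$$
This remains true with $\varepsilon_{N+1}$ replaced by $0$. Indeed, the terms with $t_k\le t$ add up to at most $\omega(t)$. By concavity, each other term is at most $\omega(t)t_k/w_k\le\omega(t)w_k$.

**6.3** Almost every $T$ is ergodic [Ma, Ve]. Choose a complement $\Gamma'$, in $\Gamma$, of the subspace of coboundaries of $L^\infty$ functions. The triples $(\Phi,\chi,\Psi)\in B^\omega_p\times\Gamma'\times L^\infty$ which satisfy (1) and $\int\Psi=0$ form a Banach space. It projects injectively onto the subspace $\mathcal S$ of solvable data.

The range of a bounded operator between Banach spaces is meagre unless it is the whole space, and it is closed if its codimension is finite. So if (b) fails for $T$, then $\mathcal S$ is closed, and the linear map $\mathcal L:\Phi\mapsto\Psi$ is bounded on $\mathcal S$. We show that this is almost surely impossible.

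On a tower, let $u\in[0,1]$ be the relative position on a floor, measured from the right, and let $i$ be the index of the floor. The map $T$ increases $i$ by one, except that it sends $(u,q-1)$ to $(u+1/a,0)$ when $u<1-1/a$.

**6.4 The case $p>1$.** For each large $k$ with $Y_k^*>0$, take a tower of twist $a_k\ge Y_k^*$ and width $w_k$. If $k_0$ is large, then $t_k\le w_k^2$.

Fix a smooth function $\vartheta\ge0$, not identically zero, supported in $[\frac14,\frac34]$. Put
$$\Psi_k(u,i)=a_k\,\vartheta\Big(u+\frac{i}{qa_k}\Big)$$
on the tower, and $\Psi_k=0$ elsewhere. On every floor, including the last one, $\Phi_k=\Psi_k-\Psi_k\circ T$ is $a_k$ times an increment of $\vartheta$ of step $1/(qa_k)$. It vanishes off the tower. Since $qw_k\ge c_1$,
$$\|\Phi_k\|_\infty+\|D\Phi_k\|_\infty\le C,\qquad\|D^2\Phi_k\|_\infty\le C/w_k,\qquad\int\Psi_k\ge ca_k .$$

By (17), the partial sums of $\sum(\varepsilon_k-\varepsilon_{k+1})\Phi_k$ are bounded in $B^\omega_\infty$, hence in $B^\omega_p$. Their transfer functions vanish near $0$, and by (16) their integrals tend to infinity. So $\mathcal L$ is unbounded.

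**6.5 The case $p=1$.** By (15), after restricting $j$ to a suitable arithmetic progression, there are towers with
$$C_1w_1\le1,\qquad 10\,C_1w_{k+1}\le w_k,\qquad\sum_k\varepsilon_ka_k=\infty,\quad\text{where now }\varepsilon_k=\omega(w_k^2).$$
For an interval $J\subset I$, let $\Xi_J$ be the primitive of $1_J/|J|-1$ which vanishes at $0$. It belongs to $\mathcal S$ by part (a), applied with $\omega(t)=t$.

Given $\Phi_0\in\mathcal S$ and $\varepsilon>0$, let $G(J\times J')$ be the mean of $\mathcal L(\Phi_0+\varepsilon\Xi_J)$ over $J'$. If $J\times J'$ is cut into subrectangles, its value is the area-weighted mean of their values.

*Claim. Consider a tower of width $w$ and twist $a$, and let $|J|,|J'|\ge C_1w$. Then $J\times J'$ has a subrectangle, with sides at least $w/10$, whose value is at least $G(J\times J')+c\,\varepsilon a$.*

Halving repeatedly and keeping the better half, we may assume $|J|,|J'|\le2C_1w$. Take floors $B_1\subset J$ and $B_2\subset J'$. Let $\kappa$ be the tent of height $1$ on the part $0.2\le u\le0.4$ of $B_2$. Put $r=\lfloor a/5\rfloor$ and
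$$m=\sum_{0\le l<qr}\kappa\circ T^{-l}.$$
On each floor, $m$ is a sum of $r$ tents supported in $0.2\le u\le0.6$, so its mean there is $r/4\ge a/25$. Two integrations by parts and changes of variable show that every $\Phi\in\mathcal S$ satisfies
$$\int m\,D\Phi=\int\big(D\kappa\circ T^{-qr}-D\kappa\big)\,\mathcal L\Phi . \tag{18}$$
The right side is a signed sum of the means of $\mathcal L\Phi$ on four subintervals of $B_2$, of length $w/10$.

Apply (18) to $\Phi=\varepsilon(\Xi_{J_1}-\Xi_{J_2})$, where $J_1$ and $J_2$ are the parts $0.2\le u\le0.6$ and $0.7\le u\le0.9$ of $B_1$. We find that a signed sum of eight values of $G$, with signs adding up to zero, is at least $\varepsilon a/25$. One of these values therefore differs from $G(J\times J')$ by at least $\varepsilon a/200$.

Extending the sides of the corresponding rectangle cuts $J\times J'$ into nine rectangles. All have sides at least $w/10$, hence relative area at least $c$. One of the nine has the required value, and the Claim follows.

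Start from $J_0=J_0'=I$. At step $k$, apply the Claim to $J_{k-1}\times J'_{k-1}$ and the $k$-th tower, with
$$\varepsilon=\varepsilon_k,\qquad\Phi_0=\sum_{1\le i<k}(\varepsilon_i-\varepsilon_{i+1})\,\Xi_{J_i},$$
and call the resulting rectangle $J_k\times J_k'$. Its value is unchanged on passing to the data of step $k+1$. Hence
$$\Phi^{(N)}=\sum_{1\le k<N}(\varepsilon_k-\varepsilon_{k+1})\,\Xi_{J_k}+\varepsilon_N\,\Xi_{J_N}$$
satisfies $\|\mathcal L\Phi^{(N)}\|_\infty\ge c\sum_{k\le N}\varepsilon_ka_k$, which tends to infinity.

On the other hand $\omega_1(D\Xi_{J_k},t)\le C\min(1,t/w_k)$. By (17), the functions $\Phi^{(N)}$ are bounded in $B_1^\omega$. So $\mathcal L$ is unbounded, and (b) is proved. ∎

## References

[AM] M. Aizenman, S. Molchanov, "Localization at large disorder and at extreme energies: an elementary derivation", *Comm. Math. Phys.* **157** (1993) 245–278.

[CE] J. Chaika, A. Eskin, "Every flat surface is Birkhoff and Oseledets generic in almost every direction", *J. Mod. Dyn.* **9** (2015) 1–23.

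[EM] A. Eskin, H. Masur, "Asymptotic formulas on flat surfaces", *Ergod. Th. Dyn. Sys.* **21** (2001) 443–478.

[EMM] A. Eskin, M. Mirzakhani, A. Mohammadi, "Isolation, equidistribution, and orbit closures for the SL(2,R) action on moduli space", *Ann. of Math.* **182** (2015) 673–721.

[FK] K. Frączek, M. Kim, "Solving the cohomological equation for locally Hamiltonian flows, part II – global obstructions", arXiv:2306.02340.

[FMM] G. Forni, S. Marmi, C. Matheus, "Cohomological equation and local conjugacy class of Diophantine interval exchange maps", arXiv:1712.02509.

[Fo1] G. Forni, "Solutions of the cohomological equation for area-preserving flows on compact surfaces of higher genus", *Ann. of Math.* **146** (1997) 295–344.

[Fo2] G. Forni, "Deviation of ergodic averages for area-preserving flows on surfaces of higher genus", *Ann. of Math.* **155** (2002) 1–103.

[Fo3] G. Forni, "Sobolev regularity of solutions of the cohomological equation", arXiv:0707.0940.

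[Ga] J. Garnett, *Bounded Analytic Functions*, Academic Press (1981).

[Ke] M. Keane, "Interval exchange transformations", *Math. Z.* **141** (1975) 25–31.

[Ma] H. Masur, "Interval exchange transformations and measured foliations", *Ann. of Math.* **115** (1982) 169–200.

[MMY1] S. Marmi, P. Moussa, J.-C. Yoccoz, "On the cohomological equation for interval exchange maps", arXiv:math/0304469.

[MMY2] S. Marmi, P. Moussa, J.-C. Yoccoz, "The cohomological equation for Roth-type interval exchange maps", *J. Amer. Math. Soc.* **18** (2005) 823–872.

[MY] S. Marmi, J.-C. Yoccoz, "Hölder regularity of the solutions of the cohomological equation for Roth type interval exchange maps", *Comm. Math. Phys.* **344** (2016) 117–139.

[Ra] G. Rauzy, "Échanges d'intervalles et transformations induites", *Acta Arith.* **34** (1979) 315–328.

[Ro] A. V. Rozhdestvenskii, "An additive cohomological equation and typical behavior of Birkhoff sums over a translation of the multidimensional torus", *Trudy Mat. Inst. Steklova* **256** (2007) 278–289.

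[SW] E. M. Stein, N. J. Weiss, "On the convergence of Poisson integrals", *Trans. Amer. Math. Soc.* **140** (1969) 35–54.

[Ve] W. Veech, "Gauss measures for transformations on the space of interval exchange maps", *Ann. of Math.* **115** (1982) 201–242.

[Vo] D. Volný, "Constructions of smooth and analytic cocycles over irrational circle rotations", *Comment. Math. Univ. Carolin.* **36** (1995) 745–764.

[Zo] A. Zorich, "Finite Gauss measure on the space of interval exchange transformations. Lyapunov exponents", *Ann. Inst. Fourier* **46** (1996) 325–370.
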